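\documentclass[11pt]{amsart}
\usepackage{amssymb,amscd}
\usepackage[margin=1.1in]{geometry}

\newtheorem*{theorem}{Theorem}
\newtheorem*{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\nr}{\mathrm{nr}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\dv}{div}

\title{Torsion cycles which die under every specialization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over an open subset of any base of finite type over $\Z$ and of positive dimension, in particular of $\Spec\Z$, we construct smooth projective families with infinitely many torsion cycle classes that specialize to zero at all closed points.
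\end{abstract}

\maketitle

Let $S$ be the spectrum of a regular domain which is finitely generated over $\Z$ and is not a field. Write $K$ for its fraction field and put $\bar\eta=\Spec\bar K$. A smooth projective morphism $f$ with geometrically connected fibers of dimension $n$, and a geometric point $\bar s$ over a closed point $s\in S$, give Cartesian squares
\begin{equation}\label{family}
\begin{CD}
V_{\bar s}@>>>\mathcal V@<<<V_{\bar\eta}\\
@VVV @VVfV @VVV\\
\bar s@>>>S@<<<\bar\eta.
\end{CD}
\end{equation}
If the prime $l$ is invertible at $s$, the $l$-primary torsion subgroups of the Chow groups of the two fibers are related by a specialization map
\begin{equation}\label{sigma}
\sigma^r_{\bar s}:CH^r(V_{\bar\eta})[l^\infty]\longrightarrow CH^r(V_{\bar s})[l^\infty].
\end{equation}

This map is injective for $r\in\{1,2,n\}$ \cite[Proposition]{Sch5}. Schoen \cite{Sch5} showed that for $2<r<n$ it can fail to be injective at every closed point. In his examples $l\in\{5,7,11,13,17\}$ and $K$ is transcendental over $\Q$. Soul\'e and Voisin \cite{SV} found non-injectivity in complex families. One may feed the non-divisibility theorems of \cite{Sch4}, \cite{To}, \cite{Di} and \cite{Sca} into Schoen's argument. This yields infinite kernels for $l>5$ over $\Q(t)$, and for all $l$ over fields of larger transcendence degree. A transcendental parameter is essential to the exterior product theorem \cite{Sch3} on which these examples rest. The infinite torsion in Griffiths groups found by Schreieder \cite{Schr} also depends on a parameter. We know of no earlier example with $\dim S=1$, and the case of number fields is explicitly left open in \cite[Remark]{Sch5}.

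Here we treat every $S$ and every $l$. For each $N$ we construct a fourfold over $\Q$ whose group $CH^3(V_{\bar\Q})$ contains an infinite direct sum of copies of $\Z/N$ that dies at every prime outside a fixed finite set. When $K$ is not a number field, for instance when $K=\F_p(t)$, one product of four curves serves for all $l$ at once, and the kernel contains an infinite direct sum of copies of $\Q_l/\Z_l$. The precise statement is the Theorem below.

Throughout, $k$ is an algebraic closure of a finite field, $G_L$ is the absolute Galois group of a field $L$, and cohomology is \'etale. Tate twists are omitted where they play no role.

\subsection*{Properties of the specialization homomorphism}
Let $\bar s=\Spec k$. In \cite{Sch5} the map \eqref{sigma} is obtained from a valuation of $\bar K$ centered at $s$, with algebraically closed residue field $\kappa\supset k$. One takes the homomorphism $CH^r(V_{\bar\eta})\to CH^r(V_\kappa)$ of \cite[20.3]{Fu} and identifies $CH^r(V_\kappa)[l^\infty]$ with $CH^r(V_{\bar s})[l^\infty]$ by \cite{Le}. A chain of specializations from $\kappa$ to $k$ over $k$ is left inverse to base change. Hence \eqref{sigma} is the restriction of a map
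\[
sp:CH^r(V_{\bar\eta})\longrightarrow CH^r(V_{\bar s})
\]
defined on all cycles. It commutes with exterior products and correspondences between varieties with good reduction, and it preserves nullhomologous cycles. We use no other property of $sp$, so our vanishing statements hold for every choice of valuation. As in \cite{Sch5} we need Soul\'e's theorem \cite{So}: \emph{a nullhomologous one-cycle on a product of three curves over $k$ is torsion in the Chow group.}

\subsection*{A divisibility result}
Over number fields Soul\'e's theorem has to be supplemented as follows.

\begin{proposition}
Let $A$ be a product of three elliptic curves over $k$. Suppose that the characteristic is odd and different from $l$. Then every nullhomologous class in $CH^2(A)$ is divisible by all powers of $l$.
\end{proposition}

We use Schoen's method of finding divisors in the fibers of a pencil by the Chebotarev theorem \cite{Sch1}, \cite{Sch2}. For the cube of the Fermat cubic, see those papers and the more precise results of Scavia and Suzuki \cite{SS}. We first describe the pencil.

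Write $E(\lambda)$ for the curve $y^2=x(x-1)(x-\lambda)$. Let $\mathcal T\subset\Spec\Z[1/2l][\lambda_1,\lambda_2,\lambda_3]$ be the open set on which the eight products $\lambda_1^{e_1}\lambda_2^{e_2}\lambda_3^{e_3}$, $e_i\in\{0,1\}$, are non-zero and distinct. At a geometric point of $\mathcal T$ put $A=\prod E(\lambda_i)$, and let $B$ be the complement of these products in $\Gm$. Let $\iota_i$ be inversion on the $i$th factor. A superscript $-$ denotes the part of a $\Q_l$-cohomology group on which every $\iota_i$ acts by $-1$.

For $b\in B$ the equation $x_1x_2x_3=b$ defines a sextic del Pezzo surface in $(\PP^1)^3$. Let $\Sigma_b$ be the normalization of its preimage in $A$. This $(\Z/2)^3$-cover is branched along the six curves $x_i=1$, $x_i=\lambda_i$, with inertia generated by $\iota_i$, and along the sides $\{x_i=0,\,x_j=\infty\}$ of the boundary hexagon, with inertia generated by $\iota_i\iota_j$. The branch divisor has normal crossings, and the two inertia groups at each crossing are distinct. So the $\Sigma_b$ form a smooth projective family, also as the point of $\mathcal T$ varies.

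The quotient of $\Sigma_b$ by the $\iota_i\iota_j$ is the double cover $w^2=b\prod(x_i-1)(x_i-\lambda_i)$, a K3 surface with twelve nodes. Thus $H^3(\Sigma_b)^-=0$, and $\mathcal H_b:=H^2(\Sigma_b,\Q_l(1))^-$ has dimension $22-12-4=6$. Since $H^2(A)^-=0$, the relative cohomology groups $\mathcal P_b=H^3(A,\Sigma_b;\Q_l(1))^-$ of the maps $\Sigma_b\to A$ form an extension of lisse sheaves on $B$,
\begin{equation}\label{ext}
0\to\mathcal H\to\mathcal P\to U\to0,\qquad U=H^3(A,\Q_l(1))^-.
\end{equation}

\begin{lemma}\label{mono}
\textup{(i)} The image of $\pi_1(B)$ is Zariski dense in the orthogonal group of $\mathcal H_b$.

\textup{(ii)} The boundary map $U\to H^1(B,\mathcal H)$ is injective.
\end{lemma}

\begin{proof}
The sheaves \eqref{ext} are lisse on the complement in $\PP^1_{\mathcal T}$ of a divisor which is finite \'etale over $\mathcal T$. As $\mathcal T$ is regular, connected and of generic characteristic zero, they are tamely ramified, and their monodromy is the same at all geometric points of $\mathcal T$ \cite[XIII]{SGA}. We may therefore work at a very general complex point.

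(i) As $b$ tends to $1$, the surface $\Sigma_b$ acquires a single node, at $x_1=x_2=x_3=1$. There the $y_i$ are coordinates on $A$, and $x_1x_2x_3-1$ has leading term $\sum c_iy_i^2$ with all $c_i\ne0$. Each $\iota_i$ reverses the orientation of the vanishing sphere, so the local monodromy on $\mathcal H_b$ is a reflection.

Contracting three disjoint sides of the hexagon turns the six curves into six lines in $\PP^2$. As $(\lambda_1,\lambda_2,\lambda_3,b)$ varies we obtain the general configuration of six lines. The monodromy group of this four-parameter family of K3 surfaces on $\mathcal H_b$ is an arithmetic subgroup of $O(2,4)$ \cite{MSY}, so its Zariski closure contains $SO_6$. It normalizes the image of $\pi_1(B)$. The closure of that image therefore contains every reflection.

(ii) The total space $\Sigma$ over $B$ is birational to $A$, so the holomorphic three-form of $A$ has non-zero class on $\Sigma$. The Hodge structure $\bigotimes H^1(E(\lambda_i))$ is simple. Hence $U$ injects into $H^3(\Sigma)^-=H^1(B,\mathcal H)$. Up to sign this is the boundary map.
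\end{proof}

\begin{proof}[Proof of the Proposition]
The group $CH^2(A)_{\hom}$ is torsion, and the $l$-adic Abel--Jacobi map
\[
AJ:CH^2(A)_{\hom}\to\varinjlim_{k_0}H^1(G_{k_0},H^3(A,\Z_l(2)))=H^3(A,\Q_l/\Z_l(2))
\]
is injective on its $l$-primary part \cite{CSS}. Here $k_0$ runs over finite fields of definition. It suffices to show that $AJ$ is surjective, a property invariant under isogeny.

Products of a divisor on two factors with a degree zero divisor on the third give all K\"unneth components other than $H^1\otimes H^1\otimes H^1$. They give this one too if two factors are supersingular, since $H^2$ of their product is then algebraic. Otherwise two factors are ordinary and have infinitely many $j$-invariants in their isogeny classes. We may then assume that $A$ comes from a point of $\mathcal T(k)$.

Suppose that $AJ$ is not surjective. The annihilator $J\subset H^3(A,\Z_l(1))$ of its image is then non-zero, stable under Frobenius, and contained in $U$. For $b\in B(k)$ the weights of $\mathcal H_b$ and $U$ are $0$ and $1$, so there is a unique Frobenius equivariant splitting $s_b:U\to\mathcal P_b$. Let $D$ be a divisor on $\Sigma_b$ with class in $\mathcal H_b$. Its image $z$ in $A$ is nullhomologous, because $H^4(A)^-=0$. If $\tilde u\in\mathcal P_b$ is an integral class lifting $u\in U$, then
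\begin{equation}\label{AJ}
\langle AJ(z),u\rangle=\pm\langle D,s_b(u)-\tilde u\rangle\quad\text{in }\Q_l/\Z_l.
\end{equation}
Indeed, choose an integral class $a\in H_3(A,\Sigma_b)$ with boundary $D$. Up to sign, $AJ(z)$ maps to the difference between $a$ and the rational class with the same boundary that is fixed by a power of Frobenius. The latter class pairs to zero with $s_b(u)$, while $\langle a,\tilde u\rangle\in\Z_l$.

Identify all stalks of \eqref{ext} by means of paths, and fix a linear section $u\mapsto\tilde u$. A fixed multiple of it takes integral values on $J$. By \eqref{AJ} the numbers
\begin{equation}\label{bounded}
\langle\delta,s_b(u)-\tilde u\rangle,\qquad u\in J,\quad b\in B(k),\quad\delta\in\mathcal H_b\text{ in the image of }\NS(\Sigma_b)\otimes\Z_l,
\end{equation}
form a bounded subset of $\Q_l$. The Tate conjecture holds for K3 surfaces in odd characteristic \cite{MP}, and the cokernel of $\NS(\Sigma_b)\otimes\Z_l\to H^2(\Sigma_b,\Z_l(1))$ is torsion free. So $\delta$ may be any integral class in $\mathcal H_b$ fixed by Frobenius.

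Fix $0\ne u\in J$, and put $c(\gamma)=\gamma\tilde u-\widetilde{\gamma u}\in\mathcal H_b$ for $\gamma$ in the arithmetic fundamental group of $B$. On the geometric group $\pi_1(B)$ this is a cocycle, non-trivial by Lemma~\ref{mono}(ii). The Zariski closure of the image of $\pi_1(B)$ in $\mathcal H_b\rtimes O(\mathcal H_b)$ meets $\mathcal H_b$ non-trivially, since algebraic cocycles of a reductive group are trivial. By Lemma~\ref{mono}(i) the closure is the whole group.

An element of $O_6$ of determinant $-1$ has $1$ as an eigenvalue, and for a general such element this eigenvalue is simple. We can therefore choose $\gamma\in\pi_1(B)$ of determinant $-1$ whose fixed space in $\mathcal H_b$ is a line not orthogonal to $c(\gamma)$. By the Chebotarev theorem there are Frobenius elements $F_j$, at points $b_j$, whose actions on $\mathcal P_b$ converge to that of $\gamma$. For large $j$ the determinant of $F_j$ on $\mathcal H_b$ is $-1$, so $F_j$ fixes a primitive integral vector $\delta_j$. Passing to a subsequence, $\delta_j\to\delta$ with $\langle\delta,c(\gamma)\rangle\ne0$.

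Put $w_j(u')=\langle\delta_j,s_{b_j}(u')-\tilde u'\rangle$. Equivariance of $s_{b_j}$ gives
\[
\langle\delta_j,c(F_j)\rangle=w_j(F_ju-u).
\]
Now $F_ju-u\to0$ in $J$, because $\gamma$ acts trivially on $U$. By \eqref{bounded} the right side tends to zero. The left side does not, which is a contradiction.
\end{proof}

\subsection*{Torsion cycles from unramified classes}
The link between fourth unramified cohomology and torsion in $CH^3$ was studied by Voisin \cite{Vo} and Ma \cite{Ma}. We set up the form of it that we need.

Let $X$ be smooth and projective over $\bar K$ and let $M$ be invertible in $K$. Put $\Lambda=\Z/M$ and $P=\Z[1/M]/\Z$, and regard $\Lambda$ as $P[M]$. The coniveau spectral sequence \cite{BO} gives exact sequences
\begin{gather*}
H^3(X,\Lambda)\to H^3_{\nr}(X,\Lambda)\xrightarrow{d_2}CH^2(X)/M\to H^4(X,\Lambda),\\
H^4(X,P)\to H^4_{\nr}(X,P)\xrightarrow{d_2}E_2^{2,3}(X,P)\to H^5(X,P).
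\end{gather*}
A class defined outside a closed set $Z$ of codimension two is unramified. Up to sign, its image under $d_2$ is represented by its boundary in cohomology with support in $Z$.

An element of $E_2^{2,3}(X,P)$ is represented by $h\otimes M^{-j}$, where $h$ lies in the sum of the groups $\bar K(Z)^*$ over subvarieties of codimension two, and $\dv h=M^j\gamma$ for a cycle $\gamma$. By the Merkurjev--Suslin theorem \cite{MS} the relations come from tame symbols, which have divisor zero. So the class of $\gamma$ is well defined. Composing with $d_2$ we obtain
\[
\Phi:H^4_{\nr}(X,P)\longrightarrow CH^3(X)_{\rm tors}.
\]
Like the spectral sequence, $\Phi$ commutes with push-forward along finite \'etale maps.

\begin{lemma}\label{Phi}
\textup{(i)} $\Phi(\omega)=0$ if and only if $d_2\omega$ has a representative with $\dv h=0$.

\textup{(ii)} $\Ker\Phi/M\Ker\Phi$ is finite.

\textup{(iii)} Let $\alpha\in H^3_{\nr}(X,\Lambda)$ with $d_2\alpha=z$, and let $\psi\in H^1(X,\Lambda)$ correspond to $c\in\Pic(X)[M]$. Then $\Phi(\alpha\cup\psi)=\pm z\cdot c$.
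\end{lemma}

\begin{proof}
(i) If $\gamma=\dv h'$, replace $h$ by $h/(h')^{M^j}$.

(ii) The elements of $E_2^{2,3}$ with a representative as in (i) form a divisible group $D$. Let $D_0$ be the kernel of $D\to H^5(X,P)$. Then $D_0/M$ is a quotient of the finite group $(D/D_0)[M]$. The group $\Ker\Phi$ is an extension of $D_0$ by a quotient of $H^4(X,P)$, and $H^4(X,P)/M$ is finite.

(iii) Cup product with $\psi$ commutes with $d_2$ up to sign. Represent $\psi$ by a function which is a unit at the generic points of $z$ and whose divisor is $M$ times a representative of $c$. Its restriction to $z$ represents $\pm d_2(\alpha\cup\psi)$ and has divisor $M(z\cdot c)$.
\end{proof}

To detect unramified classes we degenerate elliptic curves, as Gabber does in the appendix to \cite{CT}. Let $v$ be a valuation of $\bar K$ whose residue field $k$ has characteristic prime to $M$. Call an elliptic curve a Tate curve if its reduction at $v$ is multiplicative. Suppose that $X$ is the product of $e$ Tate curves and a variety with good reduction $Y_0$, possibly a point. Use Weierstrass models for the Tate curves. The generic point of the special fiber defines a valuation of $\bar K(X)$ with residue field $k(Y_0)(u_1,\dots,u_e)$, where the $u_i$ are coordinates on the multiplicative groups. The value group is divisible, so the henselization and the residue field have the same cohomology with coefficients in $\Lambda$. Restriction, followed by the residues at $u_e=0,\dots,u_1=0$, defines
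\begin{equation}\label{R}
R:H^i(\bar K(X),\Lambda)\longrightarrow H^{i-e}(k(Y_0),\Lambda(-e)).
\end{equation}
These maps are compatible with change of coefficients.

For a single Tate curve $E$ with parameter $q$, the map $R$ on $H^1(E,\Lambda)=\operatorname{Hom}(E[M],\Lambda)$ is restriction to $\mu_M\subset E[M]$, and is surjective. More precisely, suppose that $E$ has split reduction and rational $M$-torsion over a complete discretely valued field $L$. Extend $\chi\in H^1(E,\Lambda)$ to the class over $L$ which vanishes at the origin. If $Q\in E(L)=L^*/q^{\Z}$ is represented by $u$, then $u^{1/M}$ represents an $M$th part of $Q$. Hence
\begin{equation}\label{kummer}
Q^*\chi=R(\chi)\cdot(u)\quad\text{in }H^1(L,\Lambda),
\end{equation}
where $(u)$ is the Kummer class.

\subsection*{The main result}

\begin{theorem}
Let $S$ be as above, and let $n\ge4$ and $N\ge2$. After $S$ is replaced by a dense affine open subset, there are a family \eqref{family} and subgroups $\Xi^r\subset CH^r(V_{\bar\eta})$, for all $2<r<n$, such that
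\[
\sigma^r_{\bar s}(\Xi^r[l^\infty])=0
\]
for every closed point $s\in S$ and every prime $l$ invertible at $s$, and such that:

\textup{(i)} if $K$ is a number field, $\Xi^r$ is a direct sum of infinitely many copies of $\Z/N$;

\textup{(ii)} otherwise, $\Xi^r$ is a direct sum of infinitely many copies of $\bigoplus_{l\ne\operatorname{char}K}\Q_l/\Z_l$.
\end{theorem}

\noindent\emph{Proof.}
It is enough to treat $n=4$ and $r=3$. For larger $n$ one multiplies by $\PP^{n-4}$ and uses the projective bundle formula. The field $K$ contains $\Q$ in case (i), and $\F_p(t)$ or $\Q(t)$ in case (ii). Chow groups inject under extension of algebraically closed fields, and the arguments below for vanishing under $sp$ apply to any $S$. So we may construct the fourfolds, and prove non-vanishing, over these three fields.

In both constructions a class is shown to be non-zero by showing that the Galois group moves it. This idea is due to Bloch and Esnault \cite{BE}. The use of isogenies to produce infinitely many cycles goes back to Nori \cite{No}.

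\medskip
\noindent{\bf A fourfold over $\Q$.}
Put $M=64N$. Choose a prime $p\nmid M$ and a valuation $v$ of $\bar\Q$ with $v(p)=1$. Then $E=E(p)$ is a Tate curve whose parameter satisfies $v(q)=2$. Fix compatible roots $q^{1/M^j}$. Let $G_1\subset E[M]$ be the cyclic group generated by $q^{1/M}$, and let $G\subset E[M]$ be generated by its Galois conjugates. Thus $G$ is a finite group scheme over $\Q$. Put $E_3=E/G_1$ and $K'=\Q(E[M^2])$. The groups $\mu_M$, $G$ and $E_3[M]$ are constant over $K'$.

By Hilbert's irreducibility theorem there is a non-zero $\lambda\in p\Z$ such that the image of $G_{K'}$ in $\operatorname{Aut}(E(\lambda)[M])$ contains the geometric monodromy group of the Legendre family. Up to sign, that group contains every element of $SL_2(\Lambda)$ congruent to $1$ modulo $2$. Put
\[
E_1=E_2=E(\lambda),\qquad A=E_1\times E_2\times E,\qquad W=A/G_1=E_1\times E_2\times E_3.
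\]

Choose $a,b\in K'$ such that the elements $\tau a,\tau b$, for $\tau\in\operatorname{Gal}(K'/\Q)$, are all distinct. Let $e$ be an integer larger than the valuations of their differences, and put
\[
h=\frac{(x-a)(x-b)}{(x-a-p^e)(x-b-p^e)}.
\]
An isomorphism $i:\mu_M\to G_1$ gives a class $i_*(h)\in H^1(K'(x),G)$. Its corestriction to $\Q(x)$ defines a $G$-cover $C\to\PP^1$ of smooth projective curves over $\Q$. Geometrically this cover has class $\sum_\tau(\tau i)_*(\tau h)$, so the inertia group over $\tau a$ and $\tau b$ is $\tau G_1$. These groups generate $G$, so $C$ is geometrically connected. Let $G$ act on $A$ by translation in the last factor. The diagonal action on $A\times C$ is free, and
\[
V=(A\times C)/G
\]
is a smooth projective geometrically connected fourfold over $\Q$.

We now work over $\bar\Q$. Put $X=V_{\bar\Q}$ and $X_1=(A\times C)/G_1$, and consider the natural maps
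\[
\rho:A\times C\to X,\qquad\nu:X_1\to X,\qquad\pi:X_1\to W.
\]
Choose points $a_1,b_1$ of $C/G_1$ above $a,b$. Since $\Pic^0(C/G_1)$ is divisible, there is a function $h_1$ on $C/G_1$ with $\dv h_1\equiv a_1-b_1\pmod M$. The fibers of $X_1\to C/G_1$ over $a_1$ and $b_1$ have multiplicity $M$. So on $X_1$ we have $\dv h_1=Mc$ for a divisor $c$, and $(h_1)\in H^1(X_1,\Lambda)$.

Let $\mathcal A\subset H^3_{\nr}(W,\Lambda)$ consist of the classes $\alpha$ for which $d_2\alpha$ is represented by a cycle $z$ that is nullhomologous for all $l\mid M$. Define
\[
\omega_\alpha=\nu_*(\pi^*\alpha\cup(h_1))\in H^4_{\nr}(X,\Lambda),\qquad\Theta(\alpha)=\Phi(\omega_\alpha)\in CH^3(X).
\]
By Lemma~\ref{Phi}(iii), $\Theta(\alpha)=\pm\nu_*(\pi^*z\cdot c)$. This is the image of $z$ under the correspondence $\pm(\pi,\nu)_*c$, which is killed by $M$.

Shrink $S$ so that $M$ is invertible and $A$ and $V$ have good reduction. At each closed point, the Proposition shows that $sp(z)$ is divisible by $M$. Therefore
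\begin{equation}\label{dies}
sp(\Theta(\mathcal A))=0.
\end{equation}
It remains to show that $\Theta(\mathcal A)$ is large. We use the map $R:H^3(\bar\Q(W),\Lambda)\to\Lambda$ of \eqref{R}.

\begin{lemma}\label{pull}
\textup{(i)} The group $\rho^*H^4_{\nr}(X,P)$ is killed by $M^2$.

\textup{(ii)} $\rho^*\omega_\alpha=\alpha\cup\bigl(\frac{x-a}{x-b}\bigr)$, where both factors are pulled back to $A\times C$.

\textup{(iii)} If $\rho^*\omega_\alpha$ vanishes in $H^4_{\nr}(A\times C,P)$, then $R(\alpha)=0$.
\end{lemma}

\begin{proof}
Translations by points of $E$ act trivially on the unramified cohomology of $A\times C$ with torsion coefficients. This is the usual rigidity argument. Pull a class back along the action map to get an unramified class on $E$ over $\bar\Q(A\times C)$. By reciprocity, evaluation of this class on divisors factors through the Picard group, and $\Pic^0(E_{\bar\Q})$ is divisible.

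(i) It follows that a class $\rho^*\omega$ is invariant under $G$ acting on $C$ alone. Thus $|G|\rho^*\omega$ is the pull-back of its trace to $A\times\PP^1$. But $H^4_{\nr}(A\times\PP^1,P)=H^4_{\nr}(A,P)=0$, as $\dim A=3$.

(ii) The class $\rho^*\omega_\alpha$ is the sum of the translates of $\alpha\cup(h_1)$ under $G/G_1$. Since $\alpha$ is invariant, the sum is the cup product of $\alpha$ with the norm of $h_1$ to $\bar\Q(x)$. This norm is $(x-a)/(x-b)$ times an $M$th power.

(iii) The isogeny $E\to E_3$ is induced by the identity of $\Gm$, so $R(\alpha)$ may be computed on $A$. Choose $c_0\in\bar\Q$ with $v(c_0)<e$ and with $v(c_0)$ larger than the valuations of the differences of the $\tau a,\tau b$. Extend the valuation of $\bar\Q(A)$ to $\bar\Q(A)(x)$ so that $(x-a)/c_0$ has transcendental residue $\bar x$. Every $\tau h$ is then congruent to $1$. So the cover $C\to\PP^1$ splits over the henselization, and the valuation extends to $\bar\Q(A\times C)$ with residue field $k(u_1,u_2,u_3,\bar x)$. The Kummer class of $(x-a)/(x-b)$ reduces to $(\bar x)$. By (ii), the four residues send $\rho^*\omega_\alpha$ to $\pm R(\alpha)\in\Lambda\subset P$.
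\end{proof}

\begin{lemma}\label{move}
For every open normal subgroup $G_0\subset G_{K'}$ there are $\alpha\in\mathcal A$ and $F\in G_0$ such that $R(F\alpha-\alpha)$ generates $64\Lambda$.
\end{lemma}

\begin{proof}
Let $\chi_i\in H^1(E_i,\Lambda)$ be the class for which $R=\langle\,\cdot\,,\chi_i\rangle$. It is part of a basis, and $R(\chi_i)=0$. On $H^3(W,\Lambda)$ the map $R$ is, up to sign, the pairing with $\chi_1\times\chi_2\times\chi_3$. By the choice of $\lambda$ there is $g\in G_{K'}$ such that $\chi=g^{-1}\chi_1$ has $R(\chi)=\pm2$. As $g$ fixes $\chi_3$,
\begin{equation}\label{pair}
R(gt)=\pm\langle t,y\rangle\quad\text{for }t\in H^3(W,\Lambda),\qquad\text{where }y=\chi\times\chi\times\chi_3.
\end{equation}

Let $L$ be obtained from the inertia field of $v$ by adjoining $\varpi=p^{1/M^j}$. It is strictly henselian with uniformizer $\varpi$. Take $j\ge2$ so large that $G_0\cap G_L$ has index prime to $M$ in $G_L$. The field $L$ contains $K'$, and $E_1[M]$ is rational over it. Let $D=E/\langle q^{1/M^j}\rangle$, let $\phi':E_3\to D$ be the quotient map, and let $\phi$ be its dual. The Tate parameter of $D$ has valuation $2v(\varpi)$. By Hensel's lemma applied to the $j$-invariant, $D\simeq E(\mu)$ over $L$ for some uniformizer $\mu$. The Newton polygon shows that the equation
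\[
(\xi-\lambda)^2=\mu(1-\lambda)^2\xi
\]
has a root $\xi\in L$ which is a uniformizer.

Let $Z$ be the normalization of the curve $x_1x_2=\xi$ in $E_1\times E_2$. Its quotient by $(-1,-1)$ has function field $L(x_1,y_1y_2)$ and is branched over $x_1=\lambda,1,\xi,\xi/\lambda$. The coordinate
\[
x'=\frac{(x_1-\lambda)(\lambda-\xi)}{(\lambda x_1-\xi)(1-\lambda)}
\]
takes these points to $0,1,\mu,\infty$. At the Gauss valuation of $L(x_1)$ we have $x'\equiv x_1$, and $y_2^2$ is $-(\xi/x_1)^2$ times a unit congruent to $1$. So $y_2$ lies in the henselization of $L(x_1)$. This has two consequences. First, the quotient curve is $E(\mu)$ rather than its ramified quadratic twist, so we get a double cover $\delta:Z\to D$ over $L$. Second, the valuation of $L(D)$ which defines $R$ splits in $L(Z)$ into two valuations, exchanged by $(-1,-1)$. Each has residue field $k(x_1,\sqrt{x_1-1})=k(u)$, where $u$ has its zero and pole above $x_1=0$. Let $R',R''$ be the corresponding residue maps on $H^1(Z_{\bar\Q},\Lambda)$, so that $R\circ\delta_*=R'+R''$.

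Map $Z$ to $W$ using $\phi\delta$ as third coordinate, and apply $\prod_i(1-\iota_{i*})$ to its image. The resulting cycle $z$ is defined over $L$. It is nullhomologous, since this operator kills every K\"unneth component of $H^4$. Choose $\alpha_0\in H^3(W-|z|,\Lambda)$ with boundary $z$. Its image in unramified cohomology lies in $\mathcal A$. The cocycle $F\mapsto F\alpha_0-\alpha_0$ represents, up to sign, the Hochschild--Serre class of $z$ in $H^1(G_L,H^3(W,\Lambda))$ \cite[9.4]{Ja}. We compute the character
\[
\epsilon:G_L\to\Lambda,\qquad\epsilon(F)=\langle F\alpha_0-\alpha_0,y\rangle.
\]

Extend $\chi$ and $\chi_3$ to classes over $L$ which vanish at the origin. Then $\pm\epsilon$ is the push-forward to $H^1(L,\Lambda)$ of the restriction of $y$ to $z$. Let $\beta\in H^2(Z,\Lambda)$ be the pull-back of $\chi\times\chi$. It is geometrically trivial, because the class of $Z$ in $E_1\times E_2$ is fixed by $\iota_1$ and so has no component in $H^1\otimes H^1$. Hence $\beta$ defines a class $[\beta]\in H^1(G_L,H^1(Z_{\bar\Q},\Lambda))$. Since $\iota_i^*y=-y$,
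\[
\epsilon=\pm8\langle[\beta],\delta^*\phi^*\chi_3\rangle=\pm8(R'+R'')[\beta]=\pm16R'[\beta].
\]
For the second equality we used that $\phi_*=\phi'^*$ on $H^1$ and that $\phi'$ is induced by the identity of $\Gm$. For the third we used that $(-1,-1)$ fixes $\beta$.

We may compute $R'[\beta]$ over the completion $L'$ of $L(Z)$ at the first valuation, where $H^2(L',\Lambda)=H^1(G_L,H^1(k(u),\Lambda))$. The tautological point of $E_1(L')$ is represented by a unit $u_1$ with residue $u^{\pm1}$. The tautological point of $E_2(L')$ has $v(x_2)=v(\varpi)<v(\lambda)$. It therefore meets a component of the N\'eron model adjacent to the identity component, and is represented by $\varpi^{\pm1}$ times a unit. As $H^2(k(u),\Lambda)=0$, formula \eqref{kummer} gives
\[
\beta|_{L'}=\pm4\,(u_1)\cup(\varpi).
\]
Thus $\epsilon=\pm64(\varpi)$. By the choice of $L$, the Kummer character $(\varpi)$ takes a unit value at some $F_0\in G_0\cap G_L$. By \eqref{pair} we may take $\alpha=g\alpha_0$ and $F=gF_0g^{-1}$.
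\end{proof}

Let $d$ be an integer, and suppose that $d\,\Theta(\mathcal A)$ is finite. Then $d\omega_\alpha\in\Ker\Phi$ for all $\alpha$ in a subgroup of finite index. By Lemmas~\ref{Phi}(ii) and~\ref{pull}(i), the group $\rho^*\Ker\Phi$ is finite. Hence
\[
I=\{\alpha\in\mathcal A:\ \rho^*\omega_{d\alpha}=0\text{ in }H^4_{\nr}(A\times C,P)\}
\]
has finite index in $\mathcal A$. It is stable under $G_{K'}$ by Lemma~\ref{pull}(ii), and $dR(I)=0$ by Lemma~\ref{pull}(iii). Some open normal subgroup of $G_{K'}$ acts trivially on $\mathcal A/I$. Lemma~\ref{move} now gives $64d=0$ in $\Lambda$, that is, $N\mid d$.

Suppose that $l^m$ exactly divides $N$, with $m\ge1$. Take for $d$ the product of $l^{m-1}$ and the prime-to-$l$ part of $M$. We find that $l^{m-1}\Theta(\mathcal A)[l^\infty]$ is infinite. A group of finite exponent is a direct sum of cyclic groups, so $\Theta(\mathcal A)$ contains an infinite direct sum of copies of $\Z/N$. Together with \eqref{dies}, this proves (i).

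\medskip
\noindent{\bf Products of Fermat curves and elliptic curves.}
Let $K=\F_p(t)$ and $d=p^5-1$, or let $K=\Q(t)$ and $d=31\cdot121$. Let $Y$ be the Fermat curve of degree $d$. Changing notation, let
\[
E=E_t:\ y^2+xy=x^3-t,\qquad j(E_t)^{-1}=t(1-432t),
\]
and put
\[
W=Y^2\times E,\qquad V=W\times E.
\]

Let $\mathcal E\to B$ be the family $E_{u^d}$ over the open part $B$ of the affine $u$-line where it is smooth. We regard it as a surface over the algebraic closure of the prime field; it was studied by Ulmer \cite{Ul}. The substitution
\[
x=a^db^d,\qquad y=a^{2d}b^d,\qquad u=a^3b^2c
\]
identifies $\mathcal E$ birationally with the quotient of the Fermat surface $1+a^d+c^d=b^d$ by the subgroup of $\mu_d^3$ fixing $a^3b^2c$. The Fermat surface is dominated by $Y^2$ through a monomial map \cite{SK}. We obtain a dominant rational map $\theta:Y^2\dashrightarrow\mathcal E$.

Let $\Gamma$ be a two-cycle on $Y^2\times\mathcal E$ which agrees with the graph of $\theta$ over a dense open subset of $Y^2$, and put $\Gamma^-=\Gamma-[-1]_*\Gamma$. The class of $\Gamma^-$ lies in the anti-invariant part of $H^4(Y^2\times\mathcal E,\Q_l)$. By the Leray spectral sequence this part is
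\begin{equation}\label{leray}
H^2(Y^2,\Q_l)\otimes H^1(B,\mathcal L),\qquad\mathcal L_u=H^1(E_{u^d},\Q_l).
\end{equation}
For $u\in B(\bar K)$ and an isogeny $\phi:E_{u^d}\to E$ of degree invertible in $K$, the cycle
\[
z(u,\phi)=\phi_*\Gamma^-_u\in CH^2(W_{\bar K})
\]
is therefore nullhomologous.

Let $\Xi\subset CH^3(V_{\bar K})$ be generated by the products $z(u,\phi)\times\tau$, where $\tau\in\Pic^0(E_{\bar K})$ has finite order invertible in $K$. It is a countable divisible torsion group. It dies at every closed point of good reduction by the argument of \cite{Sch5}: the class $sp(z(u,\phi))$ is torsion, and $sp(\tau)$ lies in a divisible group. We must show that $\Xi[l^\infty]$ has infinite corank for each $l\ne\operatorname{char}K$.

Assume first that $K=\F_p(t)$. Call a Frobenius eigenvalue \emph{exceptional} if its slope at some place above $p$ is not in $\frac12\Z$. Slopes are normalized so that the cardinality of the ground field has slope $1$. Decompose
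\[
H^2(Y^2_k,\Q_l)=H\oplus H',
\]
where $H$ carries the exceptional eigenvalues and $H'$ the others. Divisor classes lie in $H'$.

For $m\in\Z/d$ with $6m\ne0$, the character $(3m,2m,m,-6m)$ occurs once in $H^2$ of the Fermat surface. This line descends to $\mathcal E$, and $\mu_d$ acts on it non-trivially through its action on $u$. Its eigenvalue is a Jacobi sum. By Stickelberger's theorem (see \cite{SK}), the slope at a suitable place is the average of
\[
\{w\}+\{2w\}+\{3w\}+\{-6w\}-1
\]
over the orbit of $w=m/d\in\Q/\Z$ under multiplication by $p$. Braces denote fractional parts. When $6w\notin\Z$, this function is $0$ on $(0,\frac16)$ and $1$ on $(\frac16,\frac56)$. For $m=\lfloor p/2\rfloor$ the slope is $2/5$ if $p=2$, and $1/5$ otherwise.

The class of $\Gamma^-$ in \eqref{leray} acts on $H$ as $2\theta_*$, and $\theta_*H$ contains the exceptional classes just found. Consequently:
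\begin{equation}\label{exc}
\text{the component of $[\Gamma^-]$ in $H\otimes H^1(B,\mathcal L)$ is not fixed by $\mu_d$.}
\end{equation}
Apart from $p\nmid d$, this is the only property of $d$ that we shall use.

From now on $W$, $E$ and $X=V_{\bar K}$ are taken over $\bar K$. Put $\mathsf V=H^1(E,\Q_l)$, and fix a valuation $v$ of $\bar K$ above $t=0$. There $E$ is a Tate curve with $v(q)=v(t)$. For a nullhomologous one-cycle $z$ on $W$, choose $a_z\in H^3(W-|z|,\Z_l)$ with boundary $z$. The component in $H\otimes\mathsf V$ of the cocycle $g\mapsto ga_z-a_z$ defines
\[
c(z)\in\varinjlim_LH^1(G_L,H\otimes\mathsf V),
\]
where $L$ runs over the finite extensions of $k(t)$. The transition maps are injective.

\begin{lemma}\label{rank}
The classes $c(z(u,\phi))$ span an infinite dimensional $\Q_l$-vector space.
\end{lemma}

\begin{proof}
Otherwise an open subgroup $G_0\subset G_{k(t)}$ fixes all of them. Let $L$ be obtained from the henselization of $k(t)$ at $v$ by adjoining $t^{1/m}$. Choose $m$ prime to $p$ so that $G_0\cap G_L$ has $p$-power index in $G_L$. The Tate parameter of $E/\langle q^{1/m}\rangle$ is a uniformizer. By Hensel's lemma this curve is $E_{t'}$ for a uniformizer $t'$ of $L$. Let $\phi:E_{t'}\to E$ be the dual isogeny, and let $u^d=t'$.

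Some $F\in G_0\cap G_L$ multiplies $u$ by a primitive $d$th root of unity $\zeta$. It takes $z(u,\phi)$ to $z(\zeta u,\phi)$. Now $u$ is a geometric generic point of $B$, and $\phi_*$ is an isomorphism on $\Q_l$-cohomology. Under this isomorphism, $c(z(u,\phi))$ is the restriction to the generic point of the class in \eqref{exc}. So $F$ does not fix it, a contradiction.
\end{proof}

Take $P=\Q_l/\Z_l$. The map $R$ of \eqref{R} sends $H^4_{\nr}(X,P(3))$ to $\Br(k(Y^2))[l^\infty]$. Let $\bar R$ be its composition with the quotient by the image of $H'(1)$. The kernel of $H^2(Y^2_k,\Q_l(1))\to\Br(k(Y^2))$ is the sum of the integral lattice and $\NS(Y^2_k)\otimes\Q_l$. Therefore no line of $H(1)$ dies in this quotient.

The next lemma takes the place of the exterior product theorem of \cite{Sch3}.

\begin{lemma}\label{slope}
If $\omega\in H^4_{\nr}(X,P)$ and $\Phi(\omega)=0$, then $\bar R(g\omega)=\bar R(\omega)$ for every $g\in G_{k(t)}$ which acts trivially on $\mathsf V$.
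\end{lemma}

\begin{proof}
Write $H^4(X,\Q_l(3))=U\oplus U'$, where $U=H\otimes\mathsf V\otimes\mathsf V(3)$ and $U'$ is the sum of the remaining components. At every place of a finite extension $L$ of $K$, whatever the reduction type, the Frobenius eigenvalues on $\mathsf V$ have slopes in $\frac12\Z$. So those on $U$ are exceptional. In particular all algebraic classes lie in $U'$.

We claim that $H^1(\mathcal C,U)=0$ for any smooth affine curve $\mathcal C$, with function field $L$ and finite constant field, on which $U$ is lisse. Let $j:\mathcal C_k\to\bar{\mathcal C}_k$ be the smooth completion. There is an exact sequence
\[
0\to H^1(\bar{\mathcal C}_k,j_*U)\to H^1(\mathcal C_k,U)\to\bigoplus_xU_{I_x}(-1),
\]
where $I_x$ runs over the inertia groups at infinity. Since $U$ has weight $-2$, the first term has weight $-1$ \cite[3.2.3]{De}. The eigenvalues on the last term are exceptional. So Frobenius has no fixed vector in the middle term. It also has no coinvariants on $H^0(\mathcal C_k,U)$, by weights. This proves the claim.

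By Lemma~\ref{Phi}(i), $d_2\omega$ is represented by $h\otimes l^{-m}$ with $\dv h=0$. Let $Z$ be the support of $h$. By purity, the Kummer classes of the components of $h$ extend uniquely to a class in $H^5_Z(X,\Z_l(3))$. This class is fixed by an open subgroup of $G_K$, so by weights it maps to zero in $H^5(X,\Q_l(3))$. The cohomology of $X$ is torsion free, so $H^4(X,\Q_l)$ surjects onto $H^4(X,P)$. It follows that $\omega$ is the image of a class $a\in H^4(X-Z,\Q_l(3))$ whose boundary is fixed by an open subgroup of $G_K$.

Modulo $U'$, the cocycle of $a$ takes values in $U$, and by the claim it is a coboundary. Hence $a=a_0+a_1$, where $a_0\in U$ and $a_1$ is fixed modulo $U'$ by an open subgroup of $G_K$. Every conjugate $ga_1$ has the same property.

On $\Q_l$-classes, $R$ takes values in the rational Tate module $V_l\Br(k(Y^2))$. It is equivariant for the decomposition group of $v$, and it maps $U'$ into the image of $H'(1)$. So the image of $R(ga_1)$ in $V_l\Br(k(Y^2))/H'(1)$ is fixed by a power of Frobenius.

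This quotient has no non-zero such vector. Indeed, the residue of such a vector along a curve $\Delta\subset Y^2_k$ is an element of $H^1(k(\Delta),\Q_l)$ fixed by a power of Frobenius. Its own residues lie in $\Q_l(-1)$ and so vanish. It then lies in $H^1$ of the normalization of $\Delta$, which has weight one, so it is zero. Thus the vector is unramified and lies in $V_l\Br(Y^2_k)/H'(1)=H(1)$, where all eigenvalues are exceptional.

We conclude that $\bar R(g\omega)=\bar R(ga_0)$ for all $g\in G_K$. The elements $g$ in the statement fix $a_0$.
\end{proof}

Choose $\beta\in H^1(E,\Z_l(1))$ with $R(\beta)=1$, and let $\tau_j\in\Pic^0(E)[l^j]$ correspond to $\beta$ modulo $l^j$. For any $m$, Lemma~\ref{rank} gives cycles $z_1,\dots,z_m$ of the form $z(u,\phi)$ whose classes $c(z_i)$ are linearly independent. We claim that the map
\[
(\Q_l/\Z_l)^m\to\Xi,\qquad(e_i/l^j)_i\mapsto\sum e_iz_i\times\tau_j,
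\]
has finite kernel.

If not, there is a non-zero $\Z_l$-linear combination $z$ of the $z_i$ with $z\times\tau_j=0$ for all $j$. By Lemma~\ref{Phi}(iii), the classes $\omega_j=l^{-j}a_z\cup\beta\in H^4_{\nr}(X,P)$ lie in $\Ker\Phi$. Let $L$ be a finite extension of $k(t)$ over which the $z_i$ are defined, and let $G_\infty\subset G_L$ be the kernel of the action on $\mathsf V$. The quotient $G_L/G_\infty$ is open in $SL_2(\Z_l)$ \cite{Ig}. Its $H^1$ with coefficients in $\mathsf V$ therefore vanishes, by comparison with Lie algebra cohomology \cite{La}.

So $c(z)$ restricts to a non-zero homomorphism $G_\infty\to H\otimes\mathsf V$. The span of its image is stable under $G_L$, hence has the form $H_1\otimes\mathsf V$ with $H_1\ne0$. Choose $g\in G_\infty$ whose image is not killed by $\mathrm{id}\otimes R$. Then
\[
\bar R(g\omega_j-\omega_j)=\bar R\bigl(l^{-j}(ga_z-a_z)\cup\beta\bigr)\ne0
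\]
for large $j$, contrary to Lemma~\ref{slope}. This proves the claim. As $m$ is arbitrary, (ii) holds for $\F_p(t)$.

Finally let $K=\Q(t)$ and $d=31\cdot121$. Given $l$, choose $p\in\{2,3\}$ different from $l$. The slope computed above is $2/5$ for $p=2$, $w=1/31$, and also for $p=3$, $w=1/121$. So \eqref{exc} holds in characteristic $p$ for this $d$.

Extend the $p$-adic Gauss valuation of $\Q(t)$ to $\bar K$. Its residue field is $\overline{\F_p(t)}$, the variety $V$ has good reduction, and $\Gamma$ specializes to a cycle of the same kind. Every pair $(u,\phi)$ in characteristic $p$ lifts: one lifts the \'etale kernel of the dual of $\phi$, and solves for $u$ in terms of the $j$-invariant of the quotient. The points of $l$-power order lift as well. Hence $\Xi[l^\infty]$ surjects onto the corresponding group in characteristic $p$, which has infinite corank. This completes the proof.\hfill$\square$

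\begin{remark}
The range $2<r<n$ cannot be enlarged. Nor can the group in (ii): the Chow groups of $V_{\bar\eta}$ are countable, so their torsion prime to the characteristic embeds in that group. In (i) the fourfold depends on $N$, and the subgroup has finite exponent. We do not know whether the conclusion of (ii) can hold over a number field. The proof of Lemma~\ref{slope} uses Deligne's theorem on weights for the base curve, and we have no substitute for it over a ring of integers.
\end{remark}

\end{document}
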